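\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Ball}{\mathbb B}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Propagation of chaos and coagulation for Brownian particles with Coulomb attraction in three dimensions}
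\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large population limit of $N$ Brownian particles on the three-dimensional torus that attract each other through the Coulomb force in the mean-field scaling. The formal limit is the Keller--Segel equation. We prove that this prediction is correct when the force is cut off at any vanishing length much larger than $1/N$, and that it is false without cutoff. In the latter case a positive fraction of the particles collide and stick, and the limit is a Keller--Segel system coupled to Smoluchowski's coagulation equation with additive kernel. Both proofs transfer estimates on rare events from independent particles to the interacting system, by means of $L^p$ bounds on a Radon--Nikodym density.
\end{abstract}

\section{Introduction}

The subject of this paper is the mean-field limit of self-attracting Brownian particles in three dimensions. Let $\T=\mathbb R^3/\mathbb Z^3$, let $\Phi$ solve $-\Delta\Phi=\delta_0-1$ on $\T$, and let $K=\nabla\Phi$ be the attractive Coulomb force. Near the origin it behaves like $-x/(4\pi|x|^3)$. Writing $K_\eps$ for its mollification at length $\eps$, we consider
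\begin{equation}\label{particles}
dX^i_t=\frac1N\sum_{j=1}^N K_\eps(X^i_t-X^j_t)\,dt+\sqrt{2\nu}\,dW^i_t,\qquad i=1,\dots,N.
\end{equation}
Here $\nu>0$, the $W^i$ are independent Brownian motions, and the initial positions are i.i.d.\ with density $\rho_0$. The system without cutoff, $\eps=0$, is the limit of \eqref{particles} as $\eps\to0$ with $N$ fixed; we show that this limit exists. We ask how $\mu^N_t=\frac1N\sum_i\delta_{X^i_t}$ behaves as $N\to\infty$. By exchangeability, convergence to a deterministic limit is equivalent to propagation of chaos at time $t$; see \cite{Szn}.

The natural candidate is the Keller--Segel, or Smoluchowski--Poisson, equation
\begin{equation}\label{KS}
\partial_t\bar\rho+\nabla\cdot(\bar\rho\,K*\bar\rho)=\nu\Delta\bar\rho,\qquad\bar\rho_0=\rho_0,
\end{equation}
a standard model for chemotaxis \cite{KS} and for self-gravitating Brownian matter \cite{CRS}. Its planar version has been derived without cutoff for subcritical attraction \cite{FJ,BJW}. In three dimensions the problem has, to our knowledge, remained open. The derivations we know of keep $\eps$ at or above the interparticle distance $N^{-1/3}$; see e.g.\ \cite{HL,ORT}.

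The formal derivation of \eqref{KS} discards events that have vanishing probability for a fixed pair of particles. But a particle also responds to its \emph{closest} encounter, which is an extreme value over all partners. The relative position of two clusters of $a$ and $b$ particles has drift $(a+b)K/N$, whose flux into the origin is $(a+b)/N$. This is Langevin's classical recombination rate; see \cite{Deb}. It suggests that a given pair collides with probability of order $1/N$, and a given particle with probability of order one. A cluster of $m$ particles is driven by the average of $m$ Brownian motions, so collisions slow down diffusion. We are led to the following system for the densities $c_m$ of clusters of size $m\in\N$:
\begin{equation}\label{coag}
\begin{gathered}
\partial_tc_m+\nabla\cdot(c_m\,K*\rho)=\frac\nu m\Delta c_m+\frac m2\sum_{a+b=m}c_ac_b-c_m\sum_{a\ge1}(m+a)c_a,\\
\rho=\sum_{m\ge1}mc_m,\qquad c_m(0)=\rho_0\one_{\{m=1\}}.
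\end{gathered}
\end{equation}
Here is a short form of our result; the full statement is Theorem~\ref{main}.

\begin{theorem}\label{informal}
Let $\rho_0$ be smooth and positive. If $\eps=\eps_N\to0$ and $N\eps_N\to\infty$, then $\mu^N$ converges to the solution of \eqref{KS} for as long as that solution is smooth. If $\eps=0$, then $\mu^N$ converges to the density $\rho$ in \eqref{coag} for as long as that system has a smooth solution decaying exponentially in $m$, and in particular for $t<1/(e\|\rho_0\|_\infty)$. The two limits differ for every nonconstant $\rho_0$.
\end{theorem}

Two features deserve emphasis. First, nothing is assumed about $\nu$. In contrast with the planar case, no amount of noise restores \eqref{KS} when the cutoff is absent. Second, no reaction is built into \eqref{particles}. Both the sticking and its rate come from the Coulomb force.

Let us compare with related work. For the \emph{repulsive} Coulomb force in three dimensions the formal limit is correct; see \cite{LL} and the references there. Results that ignore the sign of the force, such as \cite{Tom,CRT}, need more integrability than $K$ has, since $K\in L^p$ only for $p<3/2$. Particles with inertia, studied recently in \cite{FW,NN}, pose a different problem. Smoluchowski equations have been derived from Brownian particles with a prescribed short-range reaction \cite{LN,HR}, and sticky Keller--Segel particles were used in \cite{Fat} to study blow-up in the plane.

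After an outline of the proof, Section~\ref{S2} states the hypotheses and results, and Section~\ref{S3} works out two examples. The main estimates are formulated in Section~\ref{S4}, established in Section~\ref{S5}, and combined in Section~\ref{S6}. We write $[N]=\{1,\dots,N\}$, $|x|$ for the distance from $x\in\T$ to the origin, $\Ball(x,r)$ for balls, and $\langle\mu,\varphi\rangle=\int\varphi\,d\mu$. The value of a constant $C$ may differ between occurrences.

\subsection{Outline of the proof of Theorem~\ref{informal}}

The strategy for the system with cutoff draws on the work of Kolliopoulos, Larsson and Zhang \cite{KLZ} on maxima of mean-field systems, which builds on \cite{Jab}. They place all the dependence in a Radon--Nikodym density with respect to independent particles. They expand this density on short time intervals, and use H\"older's inequality with a large exponent to show that it does not distort products of rare events. Their densities come from sub-Gaussian interactions, and we need substitutes that tolerate $K$.

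When $N\eps\to\infty$, the relevant maximum is the largest number of particles in a small cube. We turn $k$ particles into independent Brownian motions, using the partial Girsanov transformation of Jabir, Talay and Toma\v sevi\'c \cite{JTT}. Until some cube becomes crowded, the density has bounded moments of every order. H\"older's inequality then shows that no small cube becomes crowded, which makes the singularity harmless.

When $\eps=0$, the law of the paths is not absolutely continuous with respect to independent diffusions. We therefore change measure at a fixed time, to a Poisson system of independent \emph{clusters}. The key observation is that the compression caused by $\nabla\cdot K=1-\delta_0$ exactly cancels the loss of probability through collisions. Hence no Dirac interaction appears in the evolution of the density, and we never have to estimate a collision rate. We expand the remaining source term in the fluctuation of the empirical measure. Its constant and linear parts cancel because of \eqref{coag}. The quadratic part is controlled at long range by a large deviation bound, as in the relative entropy method \cite{Yau,JW}, and at short range by Hardy's inequality.

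\section{Assumptions and main results}\label{S2}

\begin{assumption}\label{A1}
The probability density $\rho_0$ is smooth and strictly positive. The initial positions are i.i.d.\ with density $\rho_0$ and independent of the Brownian motions. For $0<\eps<1/4$ we have $K_\eps=K*\theta_\eps$, where $\theta_\eps=\eps^{-3}\theta(\cdot/\eps)$ and $\theta$ is a smooth radial probability density supported in the unit ball.
\end{assumption}

This assumption holds throughout. By Newton's theorem, $K_\eps(x)=K(x)$ for $|x|\ge\eps$, and
\begin{equation}\label{kernel}
K_\eps(x)=-\frac{x}{4\pi|x|^3}\int_{\Ball(0,|x|)}\theta_\eps+O(1)\quad(|x|<1/4),\qquad |K_\eps(x)|\le\frac{C}{(|x|+\eps)^2},
\end{equation}
uniformly in $\eps$. We set $K(0)=0$.

The \emph{sticky system} is a continuous process in which particles stay together once they have met. If $\pi_t$ is the partition of $[N]$ into clusters of coinciding particles, its equation is
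\begin{equation}\label{sticky}
dX^i_t=\frac1N\sum_{j=1}^NK(X^i_t-X^j_t)\,dt+\frac{\sqrt{2\nu}}{|B|}\sum_{j\in B}dW^j_t,\qquad i\in B\in\pi_t.
\end{equation}
The next result identifies it as the system without cutoff.

\begin{proposition}\label{P1}
Fix $N$ and $T$. The sticky system exists, is pathwise unique, and satisfies
\begin{equation}\label{moment}
\E\int_0^T\sum_{i,j:\,X^i_t\ne X^j_t}|X^i_t-X^j_t|^{-2}\,dt\le C(T)N^5.
\end{equation}
As $\eps\to0$, the solution of \eqref{particles} converges to it in probability, uniformly on $[0,T]$.
\end{proposition}

\begin{assumption}\label{A2}
The system \eqref{coag} has a smooth nonnegative solution on $[0,T]$, and there is $\alpha>0$ such that $\sup_{t\le T}\|c_m(t)\|_{C^j}\le C_je^{-3\alpha m}$ for all $j$ and $m$.
\end{assumption}

\begin{proposition}\label{P2}
Assumption~\ref{A2} holds whenever $T<1/(e\|\rho_0\|_\infty)$.
\end{proposition}

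Both propositions are proved in Section~\ref{S5}.

\begin{theorem}\label{main}
Let $T>0$, $\varphi\in C(\T)$ and $\eta>0$.
\begin{enumerate}
\item[(i)] Suppose \eqref{KS} has a smooth solution on $[0,T]$. If $\eps=\eps_N\to0$ and $N\eps_N\to\infty$, then the system \eqref{particles} satisfies
\[
\P\Big(\sup_{t\le T}|\langle\mu^N_t-\bar\rho_t,\varphi\rangle|>\eta\Big)\to0\quad\text{as }N\to\infty.
\]
\item[(ii)] Suppose Assumption~\ref{A2} holds. There is $C$ such that, for all $N,m\in\N$ and $t\le T$, the sticky system satisfies
\begin{gather*}
\P\Big(\sup_{s\le T}|\langle\mu^N_s-\rho_s,\varphi\rangle|>\eta\Big)\le Ce^{-N/C},\\
\P\bigg(\Big|\frac1N\sum_{B\in\pi_t:\,|B|=m}\varphi(X^B_t)-\langle c_m(t),\varphi\rangle\Big|>\eta\bigg)\le Ce^{-N/C},
\end{gather*}
where $X^B_t$ is the position of the cluster $B$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{fail}
As $t\to0$ we have $\rho_t-\bar\rho_t=-\frac12\nu t^2\Delta(\rho_0^2)+O(t^3)$. Hence, if $\rho_0$ is nonconstant, then for all small $t>0$ the system without cutoff does not converge to the solution of \eqref{KS}.
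\end{corollary}

\begin{proof}
Both equations have smooth solutions for a short time. Let $n=\sum_mc_m$. Summing \eqref{coag} with weights $m$ and $1$ gives
\begin{equation}\label{sums}
\partial_t\rho+\nabla\cdot(\rho\,K*\rho)=\nu\Delta n,\qquad
\partial_tn+\nabla\cdot(n\,K*\rho)=\nu\Delta\sum_m\frac{c_m}m-\rho n.
\end{equation}
At $t=0$ this yields $\partial_t\rho=\partial_t\bar\rho$ and $\partial_tn=\partial_t\bar\rho-\rho_0^2$. Differentiating the first equation and \eqref{KS} then gives $\partial_t^2(\rho-\bar\rho)=-\nu\Delta(\rho_0^2)$ at $t=0$. This vanishes identically only if $\rho_0$ is constant.
\end{proof}

\begin{remark}[Intermediate cutoffs]
By Proposition~\ref{P1} there are $\eps_N^*>0$ such that the empirical measure of \eqref{particles} converges to $\rho$ whenever $\eps_N\le\eps_N^*$. We do not estimate $\eps^*_N$, and we prove nothing for cutoffs between $\eps_N^*$ and the scale $1/N$. Since the binding energy of a pair is of order $1/(N\eps)$, we expect the transition to occur at the scale $1/(N\log N)$.
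\end{remark}

\section{Examples}\label{S3}

\begin{example}[Uniform density]
For $\rho_0=1$, the system \eqref{coag} is the homogeneous coagulation equation with additive kernel. Its solution is
\[
c_m(t)=e^{-t}\frac{(m\tau)^{m-1}}{m!}e^{-m\tau},\qquad\tau=1-e^{-t};
\]
see \cite{Ald}. Since $\tau e^{1-\tau}<1$, Assumption~\ref{A2} holds for every $T$. The fraction of particles that have not collided by time $t$ therefore converges to $\exp(-t-1+e^{-t})$, whatever the value of $\nu$. The spatial density agrees with \eqref{KS} here, although almost all particles eventually belong to large clusters.
\end{example}

\begin{example}[One Fourier mode]
Let $\rho_0=1+a\cos(2\pi x_1)$ with $0<a<1$. Corollary~\ref{fail} gives
\[
\langle\rho_t-\bar\rho_t,\cos(2\pi x_1)\rangle=2\pi^2\nu a\,t^2+O(t^3).
\]
So for small times the particles without cutoff are more concentrated around the maximum of $\rho_0$ than \eqref{KS} predicts.
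\end{example}

\section{Key lemmas}\label{S4}

Part (i) needs only one lemma. Fix $\Lambda\ge1$ and $k\in\N$. A closed dyadic cube of side $r\in[1/N,1]$ is called \emph{crowded} if it contains at least $\Lambda Nr^{5/2}+k$ particles. Let $\sigma$ be the first time at which some such cube is crowded.

\begin{lemma}[joint visits to a cube]\label{L1}
Suppose $\eps_N\to0$ and $N\eps_N\to\infty$. There is $C$ such that, for all large $N$, all cubes $Q$ of side $r\le1$, and all intervals $J\subset[0,T]$ of length at most $r^2$,
\[
\P\big(\text{each of }X^1,\dots,X^k\text{ visits }Q\text{ during }J\cap[0,\sigma]\big)\le Cr^{11k/4}.
\]
\end{lemma}

The other lemmas serve part (ii), and Assumption~\ref{A2} is imposed for the rest of this section. Put $v=K*\rho$. By \eqref{sums} we have $\int\rho=1$, so $\nabla\cdot v=1-\rho$ and \eqref{coag} becomes
\begin{equation}\label{nondiv}
L_mc_m=\frac m2\sum_{a+b=m}c_ac_b,\qquad L_m=\partial_t+v\cdot\nabla-\frac\nu m\Delta+1+mn.
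\end{equation}

\begin{lemma}[relative derivative bounds]\label{L2}
For each $j$ there is $C_j$ such that $|\nabla^jc_m|\le C_jm^jc_m$ on $[0,T]\times\T$ for all $m$.
\end{lemma}

In order to work with smooth densities we use a second regularization, the \emph{merging system}. Its state $(\pi,x)$ consists of a partition $\pi$ of $[N]$ and a position $x_B$ for each block $B\in\pi$. Each particle sits at the position of its block. The system starts from singletons and moves according to \eqref{sticky} with $K_\eps$ in place of $K$. In addition, two blocks $B,B'$ merge at their barycenter at rate
\[
\frac{|B|+|B'|}{N}\,\theta_\eps(x_B-x_{B'}).
\]

\begin{lemma}[removing the regularization]\label{L3}
For fixed $N$, the particle positions in the merging system converge to those of the sticky system as $\eps\to0$, in probability and uniformly on $[0,T]$.
\end{lemma}

To a state we associate the measures
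\[
\xi=\frac1N\sum_{B\in\pi}\delta_{(|B|,x_B)},\qquad \mu=\frac1N\sum_{B\in\pi}|B|\delta_{x_B},\qquad\mu^B=\mu-\frac{|B|}N\delta_{x_B}.
\]
Sequences of functions such as $c=(c_m)$ are viewed as functions, or densities, on $\N\times\T$. An integral over states means a sum over $\pi$ of Lebesgue integrals over $x$.

The divergence of the drift of the merging system is
\[
\sum_{\{B,B'\}}\frac{|B|+|B'|}N\big(1-\theta_\eps(x_B-x_{B'})\big),
\]
which equals $|\pi|-1$ minus the total merging rate. This is the cancellation mentioned in the outline. The adjoint of the generator $\Lcal$ is therefore
\begin{equation}\label{adjoint}
\begin{aligned}
\Lcal^*F={}&\sum_{B\in\pi}\Big(\frac\nu{|B|}\Delta_BF-(K_\eps*\mu)(x_B)\cdot\nabla_BF\Big)-(|\pi|-1)F\\
&+\sum_{B\in\pi}\frac{|B|}N\sum_{\{A,A'\}}\int\theta_\eps(y)F(\pi',x')\,dy.
\end{aligned}
\end{equation}
The inner sum runs over the unordered splittings of $B$ into two nonempty sets. In the state $(\pi',x')$, the block $B$ is replaced by $A$ at $x_B+|A'|y/|B|$ and $A'$ at $x_B-|A|y/|B|$.

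We next define the reference measure. Let $h$ be small with $1/h\in\N$, and let $\eps\le h^4$. Unless stated otherwise, constants in the proof of part (ii) are independent of $h$, $N$, $\eps$ and $t\le T$. Set
\[
z_m=m^{-2}e^{-\alpha m},\qquad g_m=c_m+h^4z_m,\qquad u_m=\nabla\log g_m.
\]
Then $|u_m|\le Cm$ by Lemma~\ref{L2}. The added tail makes $g_m$ nearly constant in space for large $m$, where diffusion is weak. Define
\[
G_t(\pi,x)=\frac{e^{-N\langle g(t),1\rangle}}{N!}\prod_{B\in\pi}N\,|B|!\,g_{|B|}(t,x_B).
\]
There are $N!/\prod_m(m!^{k_m}k_m!)$ partitions with $k_m$ blocks of size $m$. Hence the image of $G_t$ under the map $(\pi,x)\mapsto N\xi$ is the Poisson law with intensity $Ng(t)$, restricted to configurations whose sizes add up to $N$. In particular $\int G_t\le1$, and
\begin{equation}\label{poisson}
\int e^{N\langle\xi,f\rangle}G_t\le\exp\big(N\langle g,e^f-1\rangle\big).
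\end{equation}
Since $g_m\le Ce^{-\alpha m}$, it follows that
\begin{equation}\label{subgauss}
\int e^{N\langle\xi-g,f\rangle}G_t\le e^{CN\|\phi\|_2^2}\qquad\text{if }|f_m(x)|\le m\phi(x)\text{ and }\phi\le\alpha/2.
\end{equation}

The evolution of the density with respect to $G$ is driven by the residual
\[
\Rcal=(\partial_tG-\Lcal^*G)/G.
\]
To analyze it we split the force at length $h$. Let $\Gamma_1$ be radial, supported in the unit ball, smooth away from $0$, and equal to $|x|/(8\pi)$ near $0$. Then $\delta_0+\Delta^2\Gamma_1$ is smooth. Put $\Gamma=\theta_\eps*(h\Gamma_1(\cdot/h))$ and $\zeta=\theta_\eps+\Delta^2\Gamma$. These functions are even, supported in $\Ball(0,2h)$, and satisfy
\begin{equation}\label{split}
\begin{gathered}
K_\eps=K*\zeta+\nabla\Delta\Gamma,\qquad|\zeta|\le Ch^{-3},\qquad|\nabla\zeta|\le Ch^{-4},\\
|\Gamma|\le Ch,\qquad|\nabla\Gamma|\le C,\qquad|\Delta\Gamma(x)|\le C/|x|.
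\end{gathered}
\end{equation}

\begin{lemma}[expansion of the residual]\label{L4}
Let $w=\zeta*(\mu-\rho)$. Then $\Rcal=\Rcal_0+\sum_{B\in\pi}\Rcal_B$, where
\begin{align*}
\Rcal_0&=N\langle\xi-g,\,u\cdot(K*w)\rangle+N\langle\xi,q/g\rangle+O(1+Nh^4),\\
\Rcal_B&=u_{|B|}(x_B)\cdot(\nabla\Delta\Gamma*\mu^B)(x_B),
\end{align*}
and the deterministic functions $q_m$ satisfy $|q_m|\le Ch^4mz_m$.
\end{lemma}

Both parts can be estimated when no cube of side $h$ carries too much mass. Divide $\T$ into cubes $Q$ of side $h$. Let $\varphi_Q\colon\T\to[0,1]$ be smooth, equal to one on $Q$, and supported in the concentric cube of side $3h$. Put $R=1+27\sup_{t\le T}\|\rho_t\|_\infty$. Let $\Gcal$ be the set of nonnegative measures whose integral against every $\varphi_Q$ is at most $2Rh^3$. Such measures give mass at most $Ch^3$ to each ball of radius $2h$.

\begin{lemma}[long-range estimate]\label{L5}
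There are constants $C_0,C$ such that, for small $h$ and $N\ge N_0(h)$,
\[
\int\exp\big(\one_{\{\mu\in\Gcal\}}|\Rcal_0|/C_0\big)\,G_t\le e^{CNh^4}.
\]
\end{lemma}

\begin{lemma}[short-range estimate]\label{L6}
Let $\mathcal D(\psi)=\int\sum_B\frac{\nu}{|B|}|\nabla_B\psi|^2G_t$. For small $h$ and every smooth function $\psi$ of the state,
\[
\Big|\int\sum_B\one_{\{\mu^B\in\Gcal\}}\Rcal_B\,\psi^2G_t\Big|\le\mathcal D(\psi)+CNh^4\log^{10}(1/h)\int\psi^2G_t.
\]
\end{lemma}

The exponents matter. Both errors are much smaller than $Nh^3$, which is the large deviation cost of overfilling one cube.

\section{Proofs of the key lemmas}\label{S5}

\subsection{Proof of Lemma~\ref{L1}}

Let $\P'$ be the law under which $X^1,\dots,X^k$ have no drift and exert no force, the other particles and the initial law being unchanged. Under $\P'$ the first $k$ particles are independent Brownian motions, independent of the rest. Let $\mu'_t=\frac1N\sum_{j>k}\delta_{X^j_t}$, and define $\sigma'\ge\sigma$ like $\sigma$ but counting only the particles $j>k$. For $t<\sigma'$, the measure $\mu=\mu_t'$ satisfies
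\begin{equation}\label{morrey}
\mu(\Ball(x,r))\le C(r^{5/2}+1/N)\qquad\text{for all }x\in\T,\ r>0.
\end{equation}

The drifts are bounded for fixed $N$, so Girsanov's theorem applies. On $\Fcal_{\sigma'\wedge T}$ it gives $d\P/d\P'=Z=\exp(M_T-\frac12\langle M\rangle_T)$ for a $\P'$-martingale $M$ stopped at $\sigma'$. Write $H_\mu(x)=\int(|x-y|+\eps)^{-2}\mu(dy)$. By \eqref{kernel},
\begin{equation}\label{bracket}
\frac{d\langle M\rangle_t}{dt}\le C\one_{\{t<\sigma'\}}\sum_{i\le k}H_{\mu'_t}(X^i_t)^2+C\sum_{i<j\le k}H_{\delta_0/N}(X^i_t-X^j_t)^2.
\end{equation}
The first sum also covers the forces exerted \emph{by} the first $k$ particles, since $N^{-2}\sum_{j>k}|K_\eps(x-X^j)|^2\le CH_{\mu'}(x)^2$.

Suppose $\mu$ satisfies \eqref{morrey}, as $\delta_0/N$ does. Summing over dyadic shells, the region $|x-y|\ge N^{-2/5}$ contributes at most $C$ to $H_\mu(x)$. The remaining ball has mass at most $C/N$, so the Cauchy--Schwarz inequality gives
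\[
H_\mu^2\le C+\frac C{N\eps}\,\omega*\mu,\qquad\omega(x)=\frac{\eps}{(|x|+\eps)^4},\qquad\|\omega\|_1\le C.
\]
Let $p_t$ be the kernel of $e^{\nu t\Delta}$. Covering $\T$ by cubes of side $\eps$ or $\sqrt t$ and using \eqref{morrey}, we get for $t\le2$
\[
\|p_t*\omega*\mu\|_\infty\le C\min\big(\eps^{-1/2}+N^{-1}\eps^{-3},\ t^{-1/4}+N^{-1}t^{-3/2}\big).
\]
The integral of the right-hand side over $[0,2]$ is at most $C(1+1/(N\eps))\le C$. Conditioning in \eqref{bracket} on $\Fcal_s$ and on the paths of the particles $j>k$, we conclude that
\[
\E'[\langle M\rangle_t-\langle M\rangle_s\mid\Fcal_s]\le\gamma:=C(t-s)+\frac C{N\eps},\qquad0\le t-s\le1.
\]

We now use Khasminskii's argument. Write the $j$th power of $\langle M\rangle_t-\langle M\rangle_s$ as $j!$ times a time-ordered integral and condition successively. This bounds its conditional expectation by $j!\gamma^j$. Given $\lambda>0$, we can divide $[0,T]$ into a fixed number of intervals on which $\lambda\gamma\le1/2$ for all large $N$. Hence $\E'[e^{\lambda\langle M\rangle_T}]\le C(\lambda)$. By the Cauchy--Schwarz inequality, $\E'[Z^p]\le\E'[e^{(2p^2-p)\langle M\rangle_T}]^{1/2}\le C(p)$ for every $p\ge1$ and large $N$.

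Under $\P'$, each $X^i$ with $i\le k$ has density at most $\|\rho_0\|_\infty$ at the start of $J$. It therefore visits $Q$ during $J$ with probability at most $C\,\E[(r+\sup_{s\le r^2}|W_s|)^3]\le Cr^3$. The event in the lemma belongs to $\Fcal_{\sigma'\wedge T}$, and by independence its $\P'$-probability is at most $Cr^{3k}$. H\"older's inequality with $p=12$ finishes the proof.

\subsection{Proof of Lemma~\ref{L2} and Proposition~\ref{P2}}

Regard $v$ and $n\ge0$ as given smooth coefficients. Then \eqref{nondiv} is a triangular system of linear parabolic equations. The maximum principle gives
\begin{equation}\label{majorant}
0\le c_m\le y_m(t):=\frac{m^{m-1}}{m!}\|\rho_0\|_\infty^m\,t^{m-1},
\end{equation}
because $y_m'=\frac m2\sum_{a+b=m}y_ay_b$ by the classical convolution identity for labeled trees.

Let $\lambda_0=1$. Let $\lambda_j(t)\ge1$, $j\ge1$, satisfy $\lambda_j\lambda_l\le\lambda_{j+l}$, $|\partial^\beta\rho_0|\le\lambda_{|\beta|}(0)\rho_0$, and
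\begin{equation}\label{lambda}
\lambda_j'\ge C_j\sum_{l=1}^j\big(\|\nabla^lv\|_\infty\lambda_{j-l+1}+\|\nabla^ln\|_\infty\lambda_{j-l}\big),
\end{equation}
where $C_j$ is a large combinatorial constant. We claim that
\begin{equation}\label{relative}
|\partial^\beta c_m|\le\lambda_jm^jc_m,\qquad|\beta|=j.
\end{equation}
We use induction on $m$ and, for given $m$, on $j$. For $a+b=m$, Leibniz's rule and the binomial theorem give $|\partial^\beta(c_ac_b)|\le\lambda_jm^jc_ac_b$. Let $d(t)$ be the maximum of $(\pm\partial^\beta c_m-\lambda_jm^jc_m)_+$ over $x$, both signs, and $|\beta|=j$. By \eqref{lambda}, the commutator $[\partial^\beta,v\cdot\nabla+mn]c_m$ is bounded in absolute value by $\lambda_j'm^jc_m+Cd(t)$. Hence
\[
L_m(\pm\partial^\beta c_m-\lambda_jm^jc_m)\le Cd(t).
\]
The maximum principle gives $d(t)\le C\int_0^td(s)\,ds$, so $d=0$ and \eqref{relative} holds. Since \eqref{lambda} is linear in $\lambda_j$, such functions can be chosen successively, with $\lambda_j(0)$ large. This proves Lemma~\ref{L2}.

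For Proposition~\ref{P2}, map a pair $(\rho,n)$ to $(\sum_mmc_m,\sum_mc_m)$, where $c$ solves \eqref{nondiv} with $v=K*\rho$, and iterate starting from $(0,0)$. Since $eT\|\rho_0\|_\infty<1$, the $y_m$ decay exponentially, so the iterates are uniformly bounded.

We can choose the $\lambda_j$ independently of the iteration. Indeed, if \eqref{relative} holds at one stage, the next input satisfies $\|\nabla^j\rho\|_\infty+\|\nabla^jn\|_\infty+\|\nabla^jv\|_\infty\le C_j\lambda_j$. We also have the standard estimate $\|\nabla v\|_\infty\le C(1+\|\rho\|_\infty)\log(2+\|\nabla\rho\|_\infty)$. Thus \eqref{lambda} follows from $\lambda_1'=C\lambda_1\log(2+\lambda_1)$ and, for $j\ge2$, from $\lambda_j'=C\lambda_j$ with $C$ depending on $\lambda_1,\dots,\lambda_{j-1}$. These equations have global solutions.

For two inputs $(\rho,n)$ and $(\tilde\rho,\tilde n)$ in the iteration,
\[
L_m(c_m-\tilde c_m)=\frac m2\sum_{a+b=m}(c_ac_b-\tilde c_a\tilde c_b)-(v-\tilde v)\cdot\nabla\tilde c_m-m(n-\tilde n)\tilde c_m.
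\]
Induction on $m$ and the maximum principle yield
\[
|c_m-\tilde c_m|(t)\le C\,m\,y_m(t)\int_0^t\big(\|\rho-\tilde\rho\|_\infty+\|n-\tilde n\|_\infty\big)ds
\]
with $C$ independent of $m$. So the iteration converges uniformly. By \eqref{majorant} and \eqref{relative}, the limit is a smooth solution of \eqref{nondiv} with the required decay. Finally, summing \eqref{nondiv} with weights $m$ and integrating shows that $\ell=\int\rho$ solves $\ell'=\ell^2-\ell$. Hence $\ell=1$, and \eqref{nondiv} is equivalent to \eqref{coag}.

\subsection{Proof of Proposition~\ref{P1} and Lemma~\ref{L3}}

\paragraph{Construction.}
Starting from clusters at distinct positions, \eqref{sticky} has a unique solution up to $\tau=\lim_l\tau^{(l)}$, where $\tau^{(l)}$ is the first time two clusters are within distance $1/l$. Let $D$ be an even function on $\T$, smooth away from $0$ and equal to $|x|$ near $0$, and set $\nabla D(0)=0$. Write $X^{ij}=X^i-X^j$. The forces contribute
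\[
\frac1N\sum_{i,j,k}\big(\nabla D(X^{ik})-\nabla D(X^{jk})\big)\cdot K(X^{ij})
\]
to the drift of $\sum_{i,j}D(X^{ij})$. Since $D$ is Lipschitz and semiconvex and $K$ is attractive, each summand with $X^{ij}\ne0$ is at most $C/|X^{ij}|$. The one with $k=j$ is at most $C-1/(4\pi|X^{ij}|^2)$. The It\^o correction is at most $C\sum|X^{ij}|^{-1}$, summed over $X^{ij}\ne0$. The total drift is therefore bounded by
\[
\sum_{X^{ij}\ne0}\Big(\frac C{|X^{ij}|}-\frac1{4\pi N|X^{ij}|^2}\Big)\le CN^3-\frac1{8\pi N}\sum_{X^{ij}\ne0}|X^{ij}|^{-2}.
\]
As $D$ is bounded, this gives $\E\int^{\tau\wedge T}\sum|X^{ij}|^{-2}dt\le CN^4$. The drifts are thus integrable, and the positions converge at $\tau$ when $\tau$ is finite. At least two of the limits coincide. We merge all coinciding clusters and restart. There are at most $N$ stages, which proves existence, uniqueness and \eqref{moment}.

\paragraph{Convergence.}
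Let $X^\eps$ be either \eqref{particles} or the merging system, and let $\tau_1<\tau_2<\cdots$ be the collision times of the sticky system $X$. We show by induction on $k$ that, for every $s$, $\sup_{t\le s}|X^\eps_t-X_t|\to0$ in probability on $\{s<\tau_k\}$. For $k=1$ this holds because the systems agree until two particles come within distance $\eps$.

For the induction step, fix a partition $\pi$ and $r>0$. It suffices to prove convergence on the event $A$ that $\tau_k\le s<\tau_{k+1}$, $\pi_s=\pi$, and the clusters stay more than $3r$ apart on $[\tau_k,s]$. Constants may now depend on $N,r,s$. Define
\[
I(x)=\sum_{B\in\pi}\frac1{2|B|}\sum_{i,j\in B}|x^i-x^j|^2.
\]
For small $\gamma>0$, let $\mathcal O$ be the set where $I<\gamma$ and particles in different blocks of $\pi$ are more than $r$ apart. There $I$ is the sum of the squared distances to the barycenters of the blocks.

While $X^\eps\in\mathcal O$, mergers preserve these barycenters and do not increase $I$. The forces within blocks contribute $\frac1N\sum_B\sum_{i,j\in B}(x^i-x^j)\cdot K_\eps(x^i-x^j)$ to the drift of $I$, and all other contributions are bounded. By \eqref{kernel}, the drift is at most $C$. If $I\ge N\eps^2$, some pair in a block has distance in $[\eps,2\sqrt I]$, and the drift is at most $C-1/(C\sqrt I)$. Since $d\langle I\rangle\le CI\,dt$, the drift of $I^2$ is at most $C\eps^2$ throughout $\mathcal O$ when $\gamma$ is small.

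Let $\tau^{(l)}\uparrow\tau_k$ be as in the construction, and let $\tau'$ be the first exit time of $X^\eps$ from $\mathcal O$ after $\tau^{(l)}$. Optional stopping gives
\begin{equation}\label{stick}
\P\big(\tau^{(l)}\le s,\ I(X^\eps_{\tau^{(l)}})\le\gamma^2,\ I(X^\eps_{\tau'\wedge s})\ge\gamma\big)\le\gamma^2+C\eps^2/\gamma^2.
\end{equation}
By continuity of $X$ and the induction hypothesis, the following hold on $A$, outside an event whose probability vanishes as $\eps\to0$ and then $l\to\infty$. On $[\tau^{(l)},s]$ we have $I(X)\le\gamma^2/2$, with the blocks of $\pi$ at least $2r$ apart. Moreover, $|X^\eps-X|\le\gamma$ up to time $\tau^{(l)}$, and $I(X^\eps_{\tau^{(l)}})\le\gamma^2$.

Internal forces cancel in the equations for the barycenters. On $[\tau^{(l)},\tau'\wedge s]$ the barycenters of the two systems therefore solve the same Lipschitz equation with the same noise, up to drift errors $C\sqrt\gamma$. Gronwall's inequality gives $|X^\eps-X|\le C\sqrt\gamma$ there. For small $\gamma$, an exit from $\mathcal O$ by time $s$ thus requires $I\ge\gamma$, which is controlled by \eqref{stick}. Letting $\eps\to0$, $l\to\infty$ and $\gamma\to0$, in this order, completes the induction.

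\subsection{Proof of Lemma~\ref{L4}}

Define
\[
q_m(x)=L_mg_m(x)-\frac m2\sum_{a+b=m}\int\theta_\eps(y)\,g_a\Big(x+\frac bmy\Big)g_b\Big(x-\frac amy\Big)dy.
\]
We have $\|c_a\|_{C^1}\le Cz_a$, $\sum_{a+b=m}z_az_b\le Cz_m$ and $\eps\le h^4$. So \eqref{nondiv} implies $|q_m|\le Ch^4mz_m$.

Now insert $G$ into \eqref{adjoint}. The binomial coefficient that counts splittings cancels the factorials in $G$. Also, $\frac d{dt}\langle g,1\rangle=-\langle\rho,n\rangle$ by \eqref{sums}. We obtain
\[
\Rcal=-1+N\langle\xi,q/g\rangle+N\langle\xi,u\cdot(K_\eps*\mu-v)\rangle-N\langle\mu-\rho,n\rangle.
\]
By \eqref{split},
\[
K_\eps*\mu-v=K*w+\nabla\Delta\Gamma*\mu+\big[(K_\eps-K)*\rho-\Gamma*\nabla\Delta\rho\big].
\]
The bracket is $O(h^4)$ because $\|\Gamma\|_1\le Ch^4$. Since $\langle\xi,|u|\rangle\le C$, it contributes $O(Nh^4)$. The middle term gives $\sum_B\Rcal_B$, because $\nabla\Delta\Gamma(0)=0$. Finally, $\nabla\cdot(K*w)=-w$ and $\zeta*n=\theta_\eps*n+\Gamma*\Delta^2n=n+O(h^4)$. Hence
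\[
\langle g,u\cdot(K*w)\rangle=\int\nabla n\cdot(K*w)=\int nw=\langle\mu-\rho,n\rangle+O(h^4),
\]
which gives the stated form of $\Rcal_0$.

\subsection{Proof of Lemma~\ref{L5}}

Let $\lambda>0$ be small. We have $|q_m|/g_m\le Cm$. By \eqref{poisson} and $e^y-1\le ye^y$,
\[
\int e^{\lambda N\langle\xi,|q|/g\rangle}G_t\le\exp\Big(CNh^4\sum_mmz_me^{C\lambda m}\Big)\le e^{CNh^4}.
\]

If $\mu\in\Gcal$, then $\|w\|_\infty\le C$ and $\|\nabla w\|_\infty\le Ch^{-4}$. The functions with these bounds contain a finite $h^4$-net $\mathcal N$ for the uniform norm, depending only on $h$. Choose $w'\in\mathcal N$ within $h^4$ of $w$. Then
\[
\langle\xi-g,m\,\zeta*w'\rangle=\int ww'+O(h^4)=\|w'\|_2^2+O(h^4).
\]
With $f^\pm_m=\pm u_m\cdot(K*w')+m\,\zeta*w'$, it follows that
\[
\pm\langle\xi-g,u\cdot(K*w)\rangle\le\langle\xi-g,f^\pm\rangle-\|w'\|_2^2+Ch^4.
\]
The $L^1$ norms of $K$ and $\zeta$ are bounded independently of $h$. Thus $|f^\pm_m|\le m\phi$ with $\|\phi\|_\infty\le C$ and $\|\phi\|_2\le C\|w'\|_2$. For $\lambda$ small, independently of $h$, \eqref{subgauss} gives
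\[
\int_{\{\mu\in\Gcal\}}e^{\lambda N|\langle\xi-g,u\cdot(K*w)\rangle|}G_t\le2e^{CNh^4}\sum_{w'\in\mathcal N}e^{N(C\lambda^2-\lambda)\|w'\|_2^2}\le2|\mathcal N|e^{CNh^4}.
\]
We combine the two bounds by the Cauchy--Schwarz inequality, with $C_0=2/\lambda$. The set $\{\mu\notin\Gcal\}$ contributes at most one. For $N\ge N_0(h)$, all prefactors can be absorbed into $e^{CNh^4}$.

\subsection{Proof of Lemma~\ref{L6}}

Write $\ell=\log(1/h)$. Since $c_m/g_m\le\min(1,Ch^{-4}e^{-\alpha m})$, Lemma~\ref{L2} gives
\begin{equation}\label{flat}
|\nabla^jg_m|\le C\ell^5m^{-1}g_m,\qquad1\le j\le4.
\end{equation}
In particular, $g_m$ varies by a bounded factor on balls of radius $2h$.

Fix $\pi$, a block $B$ of size $m$, and the positions of the other blocks, and suppose $\mu^B\in\Gcal$. This condition does not involve $x_B$. Put $U=\Gamma*\mu^B$. By \eqref{split} and the Cauchy--Schwarz inequality,
\[
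|U|\le Ch^4,\qquad|\nabla U|\le Ch^3,\qquad|\Delta U(x)|^2\le Ch^3\int_{\Ball(x,2h)}\frac{\mu^B(dy)}{|x-y|^2}.
\]
Regard $\psi$ as a function of $x=x_B$. Hardy's inequality on a ball states that
\[
\int_{\Ball(y,2h)}\frac{\psi^2}{|x-y|^2}\,dx\le C\int_{\Ball(y,2h)}\big(|\nabla\psi|^2+h^{-2}\psi^2\big)dx.
\]
We may insert the weight $g_m$ on both sides. Integrating against $\mu^B(dy)$ then gives
\begin{equation}\label{hardy}
\int|\Delta U|^2\psi^2g_m\le Ch^6\int\big(|\nabla\psi|^2+h^{-2}\psi^2\big)g_m.
\end{equation}

The integral to be estimated is $\mathcal J=\int\psi^2\,\nabla g_m\cdot\nabla\Delta U$. Three integrations by parts give
\[
\mathcal J=-\int\psi^2U\Delta^2g_m-2\int\psi\nabla\psi\cdot\big(\Delta U\,\nabla g_m-\Delta g_m\nabla U+U\,\nabla\Delta g_m\big).
\]
By \eqref{flat} and Young's inequality, and then by \eqref{hardy} for small $h$,
\begin{align*}
|\mathcal J|&\le\frac\nu{2m}\int|\nabla\psi|^2g_m+\frac{C\ell^{10}}m\int\big(|\Delta U|^2+h^4\big)\psi^2g_m\\
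&\le\frac\nu m\int|\nabla\psi|^2g_m+C\ell^{10}h^4\int\psi^2g_m.
\end{align*}
Multiply by the remaining factors of $G_t$, integrate over the other positions, and sum over $B$ and $\pi$. Since $|\pi|\le N$, the lemma follows.

\section{Proof of Theorem~\ref{main}}\label{S6}

By approximation and scaling we may assume that $\varphi$ is smooth and $|\varphi|\le1$. Steps 1 and 2 prove part (i), and Steps 3--5 prove part (ii).

\paragraph{Step 1: small cubes do not become crowded.}
Define $\sigma$ with $k=24$ and $\Lambda=1+\sup_{t\le T}\|\bar\rho_t\|_\infty$. Take a dyadic cube $Q$ of side $r$ and an interval $J$ as in Lemma~\ref{L1}. If $\sigma\in J$ and $Q$ is crowded at time $\sigma$, then at least $(Nr^{5/2})^k$ ordered $k$-tuples of distinct particles visit $Q$ during $J\cap[0,\sigma]$. By exchangeability and Lemma~\ref{L1}, the expected number of such tuples is at most $CN^kr^{11k/4}$. So this event has probability at most $Cr^{k/4}=Cr^6$.

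For each $r$, at most $Cr^{-5}$ pairs $(Q,J)$ cover $\T\times[0,T]$. Summing over dyadic $r\le r_0$ gives
\begin{equation}\label{small}
\P\big(\sigma\le T\text{ and a cube of side at most }r_0\text{ is crowded at time }\sigma\big)\le Cr_0.
\end{equation}

\paragraph{Step 2: identifying the Keller--Segel limit.}
For any smooth $\phi$, the martingale part of $\langle\mu^N_t,\phi\rangle$ has quadratic variation $O(1/N)$, and its drift is
\[
\nu\langle\mu^N_t,\Delta\phi\rangle+\frac12\iint(\nabla\phi(x)-\nabla\phi(y))\cdot K_\eps(x-y)\,\mu^N_t(dx)\mu^N_t(dy).
\]
The integrand is bounded by $C(|x-y|+\eps)^{-1}$. For $t<\sigma$, the measure $\mu^N_t$ satisfies \eqref{morrey}. So for $r\ge\eps$, the region $|x-y|\le r$ contributes at most $C(r^{3/2}+1/(N\eps))$.

It follows that $(\mu^N_{\cdot\wedge\sigma},\sigma\wedge T)$ is tight, and that any limit point $(\mu,\tau)$ solves \eqref{KS} weakly on $[0,\tau]$, with $\mu_t(\Ball(x,r))\le Cr^{5/2}$ for $t<\tau$. In particular $|K|*\mu_t$ is bounded. Duhamel's formula gives
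\[
\mu_t-\bar\rho_t=-\int_0^t\nabla\cdot\Big(p_{t-s}*\big[(K*\mu_s)(\mu_s-\bar\rho_s)+\bar\rho_s\,K*(\mu_s-\bar\rho_s)\big]\Big)ds.
\]
Hence $\|\mu_t-\bar\rho_t\|_{TV}\le C\int_0^t(t-s)^{-1/2}\|\mu_s-\bar\rho_s\|_{TV}\,ds$, and $\mu=\bar\rho$ on $[0,\tau]$.

A cube of side $r$ has $\bar\rho_\tau$-mass at most $(\Lambda-1)r^3<\Lambda r^{5/2}$. Thus, with probability tending to one, none of the finitely many dyadic cubes of side greater than $r_0$ is crowded at time $\sigma\wedge T$. Since $r_0$ in \eqref{small} is arbitrary, $\P(\sigma\le T)\to0$. This proves part (i).

\paragraph{Step 3: an $L^p$ bound on the density of the merging system.}
Let $h$ be small, $N\ge N_0(h)$ and $\eps\le h^4$. For these fixed values, all terms in Lemma~\ref{L4} are bounded. Also, $\mu\in\Gcal$ implies $\mu^B\in\Gcal$ for all $B$. We can therefore choose a smooth function $\kappa\ge0$ of the state that vanishes when $\max_Q\langle\mu,\varphi_Q\rangle\le Rh^3$ and is so large for $\mu\notin\Gcal$ that everywhere
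\[
-\Rcal-\kappa\le\one_{\{\mu\in\Gcal\}}|\Rcal_0|-\sum_B\one_{\{\mu^B\in\Gcal\}}\Rcal_B.
\]
The size of $\kappa$ will play no role.

For smooth $\psi>0$, put $Y=\int\psi^2G_t$ and $\mathcal H=\int\psi^2\log(\psi^2/Y)G_t$. Jensen's inequality gives $\int f\psi^2G_t\le\mathcal H+Y\log\int e^fG_t$ for bounded $f$. Together with Lemmas~\ref{L5} and~\ref{L6}, this shows for small $h$ that
\begin{equation}\label{form}
-\int(\Rcal+\kappa)\psi^2G_t\le\mathcal D(\psi)+C_0\mathcal H+Nh^{7/2}Y.
\end{equation}

Let $F_t$ be the density of the merging system killed at rate $\kappa$. It solves $\partial_tF=\Lcal^*F-\kappa F$. This is a finite triangular parabolic system with smooth coefficients, so $F$ is smooth, and it is positive for $t>0$. Let $Z=F/G$. We let the exponent vary in time, as in Gross's hypercontractivity argument \cite{Gro}. Define $p=p(t)\in(1,2]$ by
\[
1-1/p=\tfrac12e^{-C_0t},\qquad\text{so that}\qquad p'=-C_0p(p-1).
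\]
Take $\psi=Z^{p/2}$, so that $Y=\int Z^pG$. Then
\[
Y'=\int\big[pZ\Lcal(Z^{p-1})-(p-1)\Lcal(Z^p)\big]G-\int\big[(p-1)\Rcal+p\kappa\big]\psi^2G+\frac{p'}p(\mathcal H+Y\log Y).
\]
In the first integral the drift terms cancel, and the diffusion terms give $-\frac{4(p-1)}p\mathcal D(\psi)$. A merger that changes the value of $Z$ to $\hat Z$ contributes its rate times $pZ\hat Z^{p-1}-Z^p-(p-1)\hat Z^p$, which is nonpositive by Young's inequality. By \eqref{form} and the choice of $p$,
\[
Y'\le(p-1)Nh^{7/2}Y+\frac{p'}pY\log Y,\qquad\text{hence}\qquad\frac d{dt}\frac{\log Y}p\le Nh^{7/2}.
\]
At time zero, $F$ equals $\prod_i\rho_0(x_i)$ on the partition into singletons and vanishes elsewhere. Since $g_1(0)\ge\rho_0$, we have $Z_0\le N!N^{-N}e^{N\langle g(0),1\rangle}\le e\sqrt N\,e^{CNh^4}$. After increasing $N_0(h)$, we conclude that
\begin{equation}\label{Lp}
\|Z_t\|_{L^{p(t)}(G_t)}\le e^{CNh^{7/2}},\qquad t\le T.
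\end{equation}

\paragraph{Step 4: transfer to the sticky system.}
For the sticky system, let $\tau$ be the first time at which $\max_Q\langle\mu^N_t,\varphi_Q\rangle\ge Rh^3$. Let $\tau^\eps$ be the same time for the merging system. No killing occurs before $\tau^\eps$. Therefore \eqref{Lp} and H\"older's inequality give, for every measurable set $A$ of states,
\begin{equation}\label{transfer}
\P\big((\pi^\eps_t,X^\eps_t)\in A,\ t<\tau^\eps\big)\le e^{CNh^{7/2}}\Big(\int_AG_t\Big)^{1-1/p(T)}.
\end{equation}
The right-hand side does not depend on $\eps$.

Let $\eps\to0$ with $N$ fixed. By Lemma~\ref{L3}, $\P(\tau^\eps\le t<\tau)\to0$. By \eqref{transfer}, the probability that $t<\tau^\eps$ and two distinct blocks are within distance $r$ tends to zero with $r$, uniformly in $\eps$. Combined with Lemma~\ref{L3}, this shows that $\P(\pi^\eps_t\ne\pi_t,\ t<\tau)\to0$. Hence \eqref{transfer} also holds for the sticky system, with $\tau$ in place of $\tau^\eps$, whenever $A$ is open.

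Now let $f$ be continuous with $|f_m|\le m\phi$, and suppose that
\begin{equation}\label{admissible}
\phi\le1,\qquad\gamma\ge h^3,\qquad\|\phi\|_2^2\le27\gamma^2h^{-3}.
\end{equation}
For small $h$ we have $|\langle g-c,f\rangle|\le Ch^4\le\gamma/4$. Apply \eqref{subgauss} to $\pm\lambda h^3\gamma^{-1}f$, with $\lambda$ a small constant. It shows that the open set $\{|\langle\xi-c,f\rangle|>\gamma/2\}$ has $G_t$-measure at most $2e^{-Nh^3/C}$. The constants and $p(T)$ are independent of $h$, so we can fix $h<\eta$ so small that the term of order $Nh^3$ dominates in \eqref{transfer}. From now on constants may depend on $h$ and $\varphi$. We have proved
\begin{equation}\label{fixed}
\P\big(|\langle\xi_t-c(t),f\rangle|>\gamma/2,\ t<\tau\big)\le Ce^{-N/C},\qquad t\le T.
\end{equation}

\paragraph{Step 5: uniformity in time and removal of the stopping time.}
Let $(\phi,\gamma)$ be either $(\varphi,h)$ or one of the pairs $(\varphi_Q,h^3)$. Then $|\phi|$ and $\gamma$ satisfy \eqref{admissible}. Taking $f_m=m\phi$, we may apply \eqref{fixed} to $S_t=\langle\mu^N_t-\rho_t,\phi\rangle$.

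The process $S$ is continuous, with $d\langle S\rangle\le C\,dt$. Symmetrizing as in Step~2 shows that its drift is bounded by $CV_t$, where
\[
V_t=1+\frac1{N^2}\sum_{X^i_t\ne X^j_t}|X^i_t-X^j_t|^{-1}.
\]
By \eqref{moment}, $\E\int_0^TV_t^2\,dt\le CN^3$. Let $\chi\colon\mathbb R\to[0,1]$ be smooth, zero on $[-\gamma/2,\gamma/2]$, and one outside $(-\gamma,\gamma)$. Apply It\^o's formula to $\chi(S)$, stopped at $\tau\wedge T$ or when $|S|$ reaches $\gamma$. This gives
\[
\P\Big(\sup_{t\le\tau\wedge T}|S_t|\ge\gamma\Big)\le\P(|S_0|>\gamma/2)+C\,\E\int_0^TV_t\,\one_{\{|S_t|>\gamma/2,\ t<\tau\}}\,dt\le Ce^{-N/C}.
\]
The last step uses Hoeffding's inequality for $S_0$, and the Cauchy--Schwarz inequality with \eqref{fixed} for the integral.

If $\tau\le T$, the definition of $R$ implies $\langle\mu^N_\tau-\rho_\tau,\varphi_Q\rangle\ge h^3$ for some $Q$. Summing the last estimate over the cubes gives $\P(\tau\le T)\le Ce^{-N/C}$. The pair $(\varphi,h)$ now yields the first bound in part (ii). The second follows from \eqref{fixed} with $\gamma=h$ and $f_a=\one_{\{a=m\}}\varphi$. Enlarging $C$ covers the finitely many $N<N_0(h)$, and the theorem is proved.

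\end{document}
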